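\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\tmix}{T_{\rm mix}}
\newcommand{\eps}{\varepsilon}

\title{Cutoff for the Swendsen-Wang dynamics\\ throughout the high-temperature phase on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
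\maketitle

\begin{abstract}
We study the Swendsen-Wang dynamics for the ferromagnetic $q$-state Potts model on $\Z^d$. For all $d,q\ge2$ and all $\beta<\beta_c$, we prove that on the $n$-vertex torus, and on the cube with free boundary, the mixing time is $\Theta(\log n)$ and there is cutoff with a window of constant size. The same holds on cubes with arbitrary boundary conditions whenever strong spatial mixing (SSM) holds. On the torus we locate the cutoff up to $O(\log\log n)$. Previously the order $\log n$ was known only under SSM, and cutoff only for small $\beta$, on the torus, with a window of order $\log\log n$. The proof rests on a uniform log-Sobolev inequality for the free Potts measure on every finite subgraph of the lattice, valid up to the critical point. This inequality also gives $O(n\log n)$ mixing of the Potts Glauber dynamics in the whole phase.
\end{abstract}

\section{Introduction}

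The ferromagnetic Potts model on a finite graph $G=(V,E)$, with $q\ge 2$ spins and inverse temperature $\beta>0$, is the distribution
\[
\mu(\sigma)\propto \exp(\beta|M(\sigma)|),\qquad \sigma\in[q]^V,
\]
where $M(\sigma)$ is the set of edges whose endpoints carry equal spins. We are mainly concerned with the cube $\{0,\dots,\ell-1\}^d$ and the torus $(\Z/\ell\Z)^d$, for $d\ge2$, and we write $n=\ell^d$. On the cube, a \emph{boundary condition} pins the spins of some subset of the inner boundary. It is \emph{free} if nothing is pinned.

The \emph{Swendsen-Wang (SW) dynamics} \cite{SW} is a non-local Markov chain, reversible for $\mu$, which moves from $X_t$ to $X_{t+1}$ in two stages:
\begin{enumerate}
\item Keep each edge of $M(X_t)$ independently with probability $p=1-e^{-\beta}$, and call the resulting set $A_t$.
\item Give each cluster (connected component) of $(V,A_t)$ an independent uniform spin. A cluster containing a pinned vertex keeps its spin.
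\end{enumerate}
Let $\Delta(t)$ be the total variation distance between the law of $X_t$ and $\mu$, maximized over $X_0$. Put $\tmix(\eps)=\min\{t:\Delta(t)\le\eps\}$ and $\tmix=\tmix(1/4)$. The chain has \emph{cutoff} if $\tmix(\eps)-\tmix(1-\eps)=o(\tmix)$ for each fixed $\eps$. The order of this difference is the \emph{window}.

Blanca, Caputo, Parisi, Sinclair and Vigoda \cite{BCPSV} proved that $\tmix=\Theta(\log n)$ on cubes, for all boundary conditions, under \emph{strong spatial mixing (SSM)}; see \cite{BCCPSV} for an extension of the upper bound to other graphs. Their theorem leaves two questions open. First, for $d,q\ge3$, SSM is expected to fail before the critical point $\beta_c=\beta_c(q,d)$ is reached \cite{GS}. Second, the theorem does not say whether convergence is abrupt. Nam and Sly \cite{NS} conjectured cutoff at all non-critical temperatures. We answer both questions in the high-temperature phase.

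\begin{theorem}\label{thm:main}
Fix $d,q\ge2$ and $\beta>0$, and assume one of the following:
\begin{itemize}
\item[\rm(F)] $\beta<\beta_c$, and $G$ is the $n$-vertex torus or the $n$-vertex cube with free boundary;
\item[\rm(S)] SSM holds, and $G$ is the $n$-vertex cube with an arbitrary boundary condition.
\end{itemize}
Then the SW dynamics has $\tmix=\Theta(\log n)$. Moreover, there is $C=C(d,q,\beta)$ such that for all $\eps\in(0,1/4]$ and all $n\ge n_0(\eps,d,q,\beta)$,
\[
\tmix(\eps)-\tmix(1-\eps)\le C\log(1/\eps).
\]
\end{theorem}

In two dimensions SSM holds for all $\beta<\beta_c=\log(1+\sqrt q)$ \cite{BDC,Al,MOS}, so case (S) has the following consequence.

\begin{corollary}
On square regions of $\Z^2$, the SW dynamics has cutoff with an $O(1)$ window for all $q\ge2$, all $\beta<\beta_c$ and all boundary conditions.
\end{corollary}

On the torus we also determine where the cutoff occurs.

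\begin{theorem}\label{thm:location}
Let $0<\beta<\beta_c$, and let $\lambda_\ell$ be the second eigenvalue of the SW dynamics on the torus of side $\ell$. Then $\lambda_\ell$ converges to a limit $\lambda_\infty\in(0,1)$, and for each fixed $\eps\in(0,1)$,
\[
\tmix(\eps)=\frac{\log n}{2\log(1/\lambda_\infty)}+O(\log\log n).
\]
\end{theorem}

The best earlier bounds covering all of case (F) were polynomial in $n$. Gheissari and Sinclair \cite{GS} obtained $O(n^2\log n)$. Blanca, Gheissari, Park and Zhang \cite{BGPZ} recently bounded the inverse spectral gap of the Glauber dynamics by $n^{1+o(1)}$, and proved a sharp comparison between the SW and Glauber dynamics. Together these give $\tmix\le n^{1+o(1)}$. On the torus, the optimal Glauber gap of Yin and Khemani \cite{YK} improves this to $O(n)$.

Cutoff for the SW dynamics on the lattice was known only on the torus and for sufficiently small $\beta$. In that regime Nam and Sly \cite{NS} proved the formula of Theorem~\ref{thm:location}, with a window of order $\log\log n$. Even for the Potts Glauber dynamics with $q\ge3$, the cutoff results we know of require small $\beta$ \cite{LS2,SY}.

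Theorem~\ref{thm:main} cannot in general be extended to $\beta=\beta_c$, where mixing on the torus is exponentially slow for large $q$ \cite{BCT}. We do not treat $\beta>\beta_c$, nor pinned boundaries when SSM fails.

\subsection{A log-Sobolev inequality up to the critical point}

Let $\cE(f)=\sum_{v}\mu[\Var(f\mid\sigma_{V\setminus v})]$. The measure $\mu$ satisfies the \emph{log-Sobolev inequality (LSI)} with constant $\gamma$ if $\Ent f^2\le\gamma\,\cE(f)$ for all $f$. Our main analytic tool is the following.

\begin{theorem}\label{thm:lsi}
For $\beta<\beta_c$ there is $\gamma=\gamma(d,q,\beta)$ such that the free Potts measure on every finite subgraph of $\Z^d$, or of a $d$-dimensional torus, satisfies the LSI with constant $\gamma$.
\end{theorem}

The classical proofs \cite{SZ,Ma,Ce} split a box into two overlapping pieces and recurse. They need SSM because the pieces inherit arbitrary boundary conditions. We keep the recursion but cut along closed edges, so that the pieces are again free. A long cluster may prevent a clean cut. In that case we stop the cluster at a layer where it is thin on average, and we pay for each vertex at which it was stopped. The induction hypothesis is designed to keep this price small. The idea of controlling long clusters by an entropy is related to the shattering--escape dichotomy of \cite{BGPZ}.

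\subsection{From entropy to cutoff}

Let $P$ be the SW transition matrix. A \emph{density} is a function $h\ge0$ of mean one.

\begin{lemma}\label{lem:contract}
Suppose $G$ has maximum degree at most $2d$ and $\mu$ satisfies the LSI with constant $\gamma$. Put $\kappa=e^{4d\beta}$ and $\theta=\gamma\kappa/(1+\gamma\kappa)$. Then every density $h$ satisfies
\[
\cE(\sqrt{Ph})\le\kappa\Ent h,\qquad \Ent Ph\le\theta\Ent h,\qquad \log\|Ph\|_2\le\theta\log\|h\|_2 .
\]
\end{lemma}

A bound like the second one also follows from the comparison in \cite{BGPZ}. We need the other two as well. The first says that after one step, a thin grid of corridors in a random position carries only a small fraction of the previous entropy. The rest of the entropy lives on separated blocks. We show that the dynamics becomes local after a bounded number of steps from any start, so these blocks are nearly independent. For independent blocks close to equilibrium, entropy and total variation control each other, and cutoff follows.

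Reducing to independent blocks, and using a hypercontractive bound on each block, goes back to Lubetzky and Sly \cite{LS1,LS2}. Their reduction uses a coalescing grand coupling, which our corridor estimate replaces.

\subsection{Further results}

Theorem~\ref{thm:lsi}, Lemma~\ref{lem:contract} and the standard mixing bounds of \cite{DSC} give the following. Its first assertion was anticipated, for cubes and tori, in \cite{BGPZ}.

\begin{corollary}
Let $\beta<\beta_c$. On every $n$-vertex subgraph of $\Z^d$ or of a torus, with free boundary, the heat-bath Glauber dynamics mixes in $O(n\log n)$ steps and the SW dynamics mixes in $O(\log n)$ steps.
\end{corollary}

\noindent\textbf{Organization of the paper:} Section~\ref{sec:back} collects notation and equilibrium estimates. Section~\ref{sec:smooth} proves Lemma~\ref{lem:contract}. Section~\ref{sec:lsi} proves Theorem~\ref{thm:lsi} and a localized form of it. Section~\ref{sec:local} shows that the dynamics becomes local, and Section~\ref{sec:lower} gives the lower bound. Theorems~\ref{thm:main} and~\ref{thm:location} are proved in Section~\ref{sec:cutoff}.

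\section{Background}\label{sec:back}

Throughout, $G$ is a finite subgraph, not necessarily induced, of $\Z^d$ or of a torus. Distances are $\ell_\infty$ distances in the ambient lattice. For $S\subseteq V$, let $S^{+r}$ be the set of vertices of $V$ within distance $r$ of $S$, and let $E(S)$ be the set of edges inside $S$. Positive constants $c,C$ depend only on $d,q,\beta$ and may change from line to line. We always take $n$ large. The symbol $\err$ stands for any quantity of size at most $Ce^{-c\log^3n}$. Square roots and polynomial multiples of such quantities are again $\err$.

\subsection{The joint measure and spatial mixing}

The Edwards--Sokal measure is
\[
\nu(\sigma,A)\propto p^{|A|}(1-p)^{|E|-|A|}\,\mathbf 1(A\subseteq M(\sigma)),
\]
where $\sigma$ respects the pinned spins. Edges of $A$ are called \emph{open}. The marginals of $\nu$ are $\mu$ and the random-cluster measure $\rho$; see \cite{Gr}. We have $Pf=\nu[\nu[f\mid A]\mid\sigma]$, so $P$ is positive semidefinite. Its second eigenvalue is denoted by $\lambda$. Every configuration on $m$ unpinned vertices has $\mu$-probability at least $e^{-b_0m}$, where $b_0=\log q+2d\beta$.

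We use the definition of SSM from \cite{BCPSV}.

\begin{definition}
SSM holds if there are $a_1,a_2>0$ with the following property. For every cube, every subset $B$ of it, and any two boundary conditions differing only in the spin of one vertex $x$, the two marginals on $B$ are at total variation distance at most $a_1e^{-a_2\dist(x,B)}$.
\end{definition}

Let $\phi_k$ be the wired random-cluster measure on $\{-k,\dots,k\}^d$, and let $\pi_k$ be the $\phi_k$-probability that the origin is connected to the boundary. In both cases (F) and (S),
\begin{equation}\label{eq:decay}
\pi_k\le Ce^{-ck}.
\end{equation}
For $\beta<\beta_c$ this is \cite[Theorem 1.2]{DRT}. Under SSM it holds because $\pi_k$ is the difference between the probabilities of $\{\sigma_0=1\}$ under the all-$1$ and the all-$2$ boundary conditions.

\subsection{Entropy and log-Sobolev inequalities}

We write $\Ent_\pi g=\pi[g\log(g/\pi[g])]$, omitting the subscript when $\pi=\mu$, and $D(\cdot\|\cdot)$ for relative entropy. Marginals are indicated by subscripts, as in $\mu_B$. For $W\subseteq V$ put
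\[
\Ent_W h=\mu[\Ent(h\mid\sigma_{V\setminus W})]=\Ent h-\Ent(\mu[h\mid\sigma_{V\setminus W}]),\qquad
\cE_W(f)=\sum_{v\in W}\mu[\Var(f\mid\sigma_{V\setminus v})].
\]
Averaged conditional entropies and variances decrease under further conditioning. We also use Pinsker's inequality, data processing, tensorization of the LSI, and the variational inequality
\begin{equation}\label{eq:var}
\pi[g\varphi]\le\Ent_\pi g+\pi[g]\log\pi[e^\varphi]\qquad(g\ge0).
\end{equation}
By continuity of Shannon entropy, changing a law on $[q]^B$ by $\err$ in total variation changes its Shannon entropy, and its relative entropy with respect to $\mu_B$, by $\err$.

Rothaus's inequality \cite{Ro} states that, for any probability measure $\pi$ and real $f$,
\begin{equation}\label{eq:rothaus}
\Ent_\pi f^2\le\Ent_\pi\big((f-\pi[f])^2\big)+2\Var_\pi f .
\end{equation}
As in \cite{BG}, set $\cN(f)=\sup_{a\in\mathbb R}\Ent((f+a)^2)$. This is finite by \eqref{eq:rothaus}, and letting $a\to\infty$ shows that $\cN(f)\ge2\Var f$.

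Finally, SSM implies the LSI on all cubes and for all boundary conditions, with a uniform constant. This follows from the even/odd factorization $\Ent h\le C(\Ent_{\rm even}h+\Ent_{\rm odd}h)$ of \cite[Theorem 4.3]{CP}, in the form recorded in \cite[Section 4.2]{BCPSV}, by tensorizing on each sublattice.

\subsection{Long clusters}

Let $E_k(v)$ be the set of edges having an endpoint at distance less than $k$ from $v$. On the torus we always have $k<\ell/2$. Call $v$ \emph{$k$-long} in $A$ if its cluster in $A\cap E_k(v)$ reaches distance $k$ from $v$ and contains no pinned vertex.

\begin{lemma}\label{lem:long}
Under $\nu$, given the spins at distance at least $k$ from $v$ and the edges outside $E_k(v)$, the vertex $v$ is $k$-long with probability at most $\pi_k$. If $\cL$ is the number of $k$-long vertices in a set $S$, then for all $g\ge0$,
\begin{equation}\label{eq:long}
\nu[g\cL]\le(5k)^d\Ent_\nu g+2|S|\pi_k\,\nu[g].
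\end{equation}
\end{lemma}

\begin{proof}
Condition also on the clusters of the pinned vertices in $A\cap E_k(v)$. If they contain $v$, then $v$ is not long. Otherwise the remaining edges of $E_k(v)$ are distributed as $\phi_k$ conditioned on a decreasing event. This event says that edges missing from $G$ or touching those clusters are closed, and that no two boundary vertices with different spins are connected. The FKG inequality gives the first claim.

Split $S$ into at most $(5k)^d$ classes $S_i$, each with pairwise distances greater than $2k$. By the first claim, the number $\cL_i$ of long vertices in $S_i$ satisfies $\log\nu[e^{\cL_i}]\le2|S_i|\pi_k$. Apply \eqref{eq:var} to each class and sum.
\end{proof}

The next lemma contains standard mixing estimates (compare \cite{Al}). We need them on arbitrary subgraphs.

\begin{lemma}\label{lem:mix}
Suppose that no vertex is pinned.
\begin{itemize}
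\item[\rm(a)] Any two conditionings on spins at distance at least $k$ from $B$ give marginals on $B$ within total variation distance $2|B|\pi_k$.
\item[\rm(b)] If $\dist(S_1,S_2)\ge2k+2$ and $|V|\pi_k\le1$, then
$\mu(\sigma_{S_1},\sigma_{S_2})=(1+O(|V|\pi_k))\,\mu(\sigma_{S_1})\mu(\sigma_{S_2})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $S$ be the set of all vertices at distance at least $k$ from $B$. It suffices to compare a conditioning $\xi$ on $S$ with the all-$1$ conditioning. On the edges outside $E(S)$, the first edge law is the second conditioned on a decreasing event. We can therefore reveal, one at a time, the edges touching the cluster of $S$ in the second configuration, keeping the first configuration below the second. When this exploration stops, the unexplored vertices carry the same free measure in both systems. They include $B$ except with probability $|B|\pi_k$, by Lemma~\ref{lem:long}.

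(b) Delete the edges between $S_1^{+k}$ and its complement one at a time. Each deletion multiplies the partition function with prescribed $(\sigma_{S_1},\sigma_{S_2})$ by the conditional mean of a bounded positive function of two spins. By (a), applied in the current subgraph, this factor is independent of $(\sigma_{S_1},\sigma_{S_2})$ up to $1+O(\pi_k)$. After the last deletion the partition function factorizes. So $\mu(\sigma_{S_1},\sigma_{S_2})$ is a product of a function of $\sigma_{S_1}$ and a function of $\sigma_{S_2}$, up to a factor $e^{O(|V|\pi_k)}$.
\end{proof}

\section{The LSI implies fast mixing: proof of Lemma~\ref{lem:contract}}\label{sec:smooth}

We prove a slightly stronger statement, which is needed in Section~\ref{sec:local}. Isolated vertices play a role similar to the one in \cite{BCSV}. Applying a functional inequality to the \emph{output} of a step is also the strategy of \cite{BR} for systematic scans.

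\begin{lemma}\label{lem:smooth}
Assume the hypotheses of Lemma~\ref{lem:contract}. Let $g(\sigma,A)$ be a density with respect to $\nu$ that does not depend on the spins of the unpinned vertices isolated in $A$. Then $F=\nu[g\mid\sigma]$ satisfies
\[
\cE(\sqrt F)\le\kappa(\Ent_\nu g-\Ent F),\qquad \Ent F\le\theta\Ent_\nu g,\qquad \log\|F\|_2\le\theta\log\|g\|_2 .
\]
\end{lemma}

\begin{proof}
For unpinned $v$, let $I_v$ be the event that $v$ is isolated, and let $F_v=\nu[g\mid\sigma,I_v]$. Then $F_v$ does not depend on $\sigma_v$.

Fix $\sigma$ with $F(\sigma)>0$. Let $\omega=\nu(\cdot\mid\sigma)$, which is a product measure on the edges, and let $\omega'=(g/F)\,\omega$. Then $F_v/F=\omega'(I_v)/\omega(I_v)$ and $\omega(I_v)\ge e^{-2d\beta}$. By Pinsker's inequality, $(F_v/F-1)^2$ is at most $\kappa/2$ times the relative entropy of the marginals of $\omega'$ and $\omega$ on the edges at $v$. Each edge has two endpoints, so by Shearer's inequality these relative entropies sum to at most $2D(\omega'\|\omega)$. Hence
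\begin{equation}\label{eq:point}
\sum_v(F-F_v)^2\le\kappa F^2D(\omega'\|\omega)=\kappa F\,\Ent_\nu(g\mid\sigma).
\end{equation}
Where $F=0$, all the $F_v$ vanish too.

Since $F_v$ does not depend on $\sigma_v$, we have $\cE(\sqrt F)\le\sum_v\mu[(\sqrt F-\sqrt{F_v})^2]$. Using $(\sqrt F-\sqrt{F_v})^2\le(F-F_v)^2/F$ and \eqref{eq:point} gives the first claim. Combining it with the LSI gives the second.

For the third, \eqref{eq:point} and Jensen's inequality under the probability measure $Fg\,\nu/\|F\|_2^2$ give
\[
\cE(F)\le\kappa\,\nu[Fg\log(g/F)]\le\kappa\|F\|_2^2\log\big(\|g\|_2^2/\|F\|_2^2\big).
\]
Jensen's inequality under $F^2\mu/\|F\|_2^2$ gives $\Ent F^2\ge\|F\|_2^2\log\|F\|_2^2$. The LSI now yields $\log\|F\|_2\le\gamma\kappa(\log\|g\|_2-\log\|F\|_2)$.
\end{proof}

Lemma~\ref{lem:contract} follows by taking $g=\nu[h\mid A]$, since $\Ent_\nu g\le\Ent h$ and $\|g\|_2\le\|h\|_2$. Linearizing at $h=1$ gives $\lambda^2\le\theta$. The initial entropy is at most $b_0n$, so Pinsker's inequality gives
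\begin{equation}\label{eq:upper}
\Delta(t)^2\le b_0n\,\theta^t .
\end{equation}

\section{The LSI in the high-temperature phase}\label{sec:lsi}

We prove Theorem~\ref{thm:lsi} in a stronger form, where any set of vertices may be left out of the Dirichlet form at a price.

\begin{definition}
A graph without pinned vertices satisfies $\LS(\gamma,b)$ if, for all $Z\subseteq V$ and all real $f$,
\[
\Ent f^2\le\gamma\,\cE_{V\setminus Z}(f)+b|Z|\,\mu[f^2].
\]
\end{definition}

\begin{theorem}\label{thm:strong}
If $\beta<\beta_c$, there are $\gamma,C$ such that every subgraph of the cube or torus of side $\ell\ge3$ satisfies $\LS(\gamma,C\log\ell)$.
\end{theorem}

Theorem~\ref{thm:lsi} is the case $Z=\emptyset$.

\subsection{Proof of Theorem~\ref{thm:strong}}

\noindent\textbf{Overview.} At the initial scale, $\gamma$ may be very large while $b$ is a fixed constant. The error caused by long clusters will be proportional to $b$ and will not involve $\gamma$. This allows the induction to start. The key estimate is the following lemma, whose proof is deferred to Section~\ref{sec:interior}.

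\begin{lemma}\label{lem:interior}
Let $\beta<\beta_c$, let $G$ have no pinned vertices, let $N\ge|V|$ be large, and let $w\ge2\lceil\log^2N\rceil$ be an integer. Suppose that every subgraph of $G$ with vertex set in $W^{+w}$ satisfies $\LS(\gamma,b)$. Then for all $Z\subseteq V$ and all real $f$,
\[
\Ent_Wf^2\le\gamma\,\cE_{W^{+w}\setminus Z}(f)+(b+2)\,|Z\cap W^{+w}|\Var f+C(b+2)\frac{\log^{2d}N}{w}\,\cN(f).
\]
\end{lemma}

We combine it with Cesi's two-block inequality \cite{Ce}. Suppose that $\mu(\sigma_{S_1},\sigma_{S_2})$ is within a factor $1\pm\delta$ of $\mu(\sigma_{S_1})\mu(\sigma_{S_2})$, and let $W_i=V\setminus S_i$. Then
\begin{equation}\label{eq:two}
(1-2\delta)\Ent h\le\Ent_{W_1}h+\Ent_{W_2}h .
\end{equation}
Indeed, for a density $h$ and $h_i=\mu[h\mid\sigma_{S_i}]$,
\[
\Ent h_1+\Ent h_2-\Ent h=\mu\Big[h\log\frac{h_1h_2}{h}\Big]\le\mu[(h_1-1)(h_2-1)]\le\delta\|h_1-1\|_1\|h_2-1\|_1\le2\delta\Ent h .
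\]

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
For $0\le i\le d$, let $\mathcal G(L,i)$ be the class of subgraphs of $\Z^d$ whose projections have diameter at most $3L/2$ on the first $i$ axes and at most $L$ on the others. Thus $\mathcal G(L,d)=\mathcal G(3L/2,0)$.

\emph{Initial scale.} For every $L_0$ there is $\gamma_0<\infty$ such that all graphs in $\mathcal G(L_0,0)$ satisfy $\LS(\gamma_0,b_0)$. To see this, write
\[
\Ent f^2=\Ent_{V\setminus Z}f^2+\Ent(\mu[f^2\mid\sigma_Z]).
\]
The last term is at most $b_0|Z|\mu[f^2]$. The other is at most $\gamma_0\cE_{V\setminus Z}(f)$, because only finitely many conditional measures occur.

\emph{Induction step.} Suppose all graphs in $\mathcal G(L,i-1)$ satisfy $\LS(\gamma,b)$, with $L$ large and $b\le L^{1/8}$. Let $G\in\mathcal G(L,i)$, placed so that $0\le x_i\le3L/2$ on $V$. Put $w=\lfloor\sqrt L\rfloor$ and choose at least $\sqrt L/10$ integers $a$ for which the intervals $(a-2w,a+2w]$ are disjoint subsets of $(L/2,L]$. For each such $a$, let
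\[
W_1=\{x\in V:x_i\le a+w\},\qquad W_2=\{x\in V:x_i>a-w\}.
\]
The complements of these sets are more than $2w$ apart. By Lemma~\ref{lem:mix}(b), inequality \eqref{eq:two} holds with $\delta=1/L$. Subgraphs on $W_1^{+w}$ or on $W_2^{+w}$ belong to $\mathcal G(L,i-1)$, so Lemma~\ref{lem:interior} applies with $N=(2L)^d$.

We average over $a$, as in \cite{Ma,Ce}. The overlaps $W_1^{+w}\cap W_2^{+w}$ are disjoint for different $a$, so
\[
\Big(1-\frac2L\Big)\Ent f^2\le\Big(1+\frac{10}{\sqrt L}\Big)\Big[\gamma\,\cE_{V\setminus Z}(f)+(b+2)|Z|\Var f\Big]+C(b+2)\frac{\log^{2d}L}{\sqrt L}\,\cN(f).
\]
The right side does not change when a constant is added to $f$. We may therefore replace $\Ent f^2$ on the left by $\cN(f)$ and absorb the last term. Since $\Var f\le\mu[f^2]$, it follows that $G$ satisfies $\LS(\gamma',b')$ with
\[
\gamma'=(1+L^{-1/4})\gamma,\qquad b'=(1+L^{-1/4})(b+2).
\]

After $m$ steps the scale is at least $L_0(3/2)^{m/d-1}$. Take $L_0$ so large that the product of all the factors $1+L^{-1/4}$ is at most $2$. Then after $m$ steps the constants are at most $2\gamma_0$ and $2(b_0+2m)$. For large $L_0$ the condition $b\le L^{1/8}$ therefore persists, and $b=O(\log L)$. This proves the theorem for cubes.

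\emph{The torus.} Small tori are handled like the initial scale. A subgraph of a large torus that avoids one coordinate hyperplane in every direction is isomorphic to a subgraph of the cube. We remove this restriction one direction at a time. For direction $i$, take $w=\lfloor\sqrt\ell\rfloor$ and let $S_1,S_2$ be the sets of vertices within distance $2w$ of $\{x_i=0\}$ and of $\{x_i=\lfloor\ell/2\rfloor\}$. For $W_j=V\setminus S_j$, each set $W_j^{+w}$ avoids a hyperplane in direction $i$. The argument above, without averaging, turns $\LS(\gamma,b)$ into $\LS(3\gamma,3(b+2))$. Only $d$ such steps are needed.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:interior}}\label{sec:interior}

Put $k=\lceil\log^2N\rceil$, $u=f-\mu[f]$ and $O_j=\{v:\dist(v,W)\ge j\}$. For $1\le j\le w-k$, let $C_j$ be the set of vertices joined to $O_w$ by an open path inside $O_j$. Let $Y_j=C_j\setminus O_{j+1}$, and let $\cF_j$ be the $\sigma$-field generated by $C_j$ and the spins on it. The sets $Y_j$ are disjoint and consist of $k$-long vertices. Hence $\sum_j|Y_j|\le\cL$, the number of $k$-long vertices in $V$.

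The $\sigma$-field $\cF_j$ is determined by $\sigma_{V\setminus W}$ and $A\cap E(V\setminus W)$. Given $\sigma_{V\setminus W}$, these edges are independent of $\sigma_W$. Therefore
\begin{equation}\label{eq:cond}
\Ent_Wf^2\le\nu[\Ent_\nu(f^2\mid\cF_j)].
\end{equation}

Given $\cF_j$, all edges between $C_j$ and $O_j\setminus C_j$ are closed, and a closed edge has weight $1-p$ whatever the spins. Let $G'$ be the graph on $V'=(V\setminus C_j)\cup Y_j$ formed by the edges inside $V\setminus C_j$ and the edges between $Y_j$ and $V\setminus O_j$. The conditional law $\mu'$ of the spins is then the free Potts measure of $G'$ conditioned on the revealed values $\xi$ on $Y_j$. Note that $V'\subseteq W^{+w}$.

Let $Z'=Y_j\cup(Z\cap V')$. Apply $\LS(\gamma,b)$ on $G'$ to $g\,\mathbf 1(\sigma_{Y_j}=\xi)$, and divide by the probability of $\xi$. This gives, for all real $g$,
\[
\Ent_{\mu'}g^2\le\gamma\,\cE'_{V'\setminus Z'}(g)+b|Z'|\,\mu'[g^2],
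\]
where $\cE'$ is the Dirichlet form of $\mu'$. If $Z'=\emptyset$, take $g=f$. Otherwise take $g=f-\mu'[f]$ and use \eqref{eq:rothaus}. In both cases,
\[
\Ent_{\mu'}f^2\le\gamma\,\cE'_{V'\setminus Z'}(f)+(b+2)\big(|Y_j|+|Z\cap W^{+w}|\big)\,\mu'[u^2].
\]

Now take expectations. Conditioning decreases averaged variances, so the first term contributes at most $\gamma\,\cE_{W^{+w}\setminus Z}(f)$. Using \eqref{eq:cond} and averaging over $j$, we get
\[
\Ent_Wf^2\le\gamma\,\cE_{W^{+w}\setminus Z}(f)+(b+2)|Z\cap W^{+w}|\Var f+\frac{b+2}{w-k}\,\nu[u^2\cL].
\]
By \eqref{eq:long} and \eqref{eq:decay}, $\nu[u^2\cL]\le(5k)^d\Ent u^2+2N\pi_k\Var f\le Ck^d\cN(f)$. \qed

\subsection{A localized inequality}

The rest of the paper uses only \eqref{eq:decay} and the following three properties. This lets us treat cases (F) and (S) together.

\begin{proposition}\label{prop:three}
In cases {\rm(F)} and {\rm(S)}:
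\begin{itemize}
\item[\rm(a)] $\mu$ satisfies the LSI with a constant independent of $n$ and of the boundary condition.
\item[\rm(b)] If $\dist(S_1,S_2)\ge\log^4n$, then $\mu(\sigma_{S_1},\sigma_{S_2})=(1+\err)\,\mu(\sigma_{S_1})\mu(\sigma_{S_2})$.
\item[\rm(c)] For all $W\subseteq V$, all integers $w\ge\log^4n$ and all densities $h$,
\[
\Ent_Wh\le C\,\cE_{W^{+w}}(\sqrt h)+Cw^{-1}(\log n)^{2d+1}\cE(\sqrt h)+\err .
\]
\end{itemize}
\end{proposition}

\begin{proof}
In case (F), part (a) is Theorem~\ref{thm:lsi} and part (b) is Lemma~\ref{lem:mix}(b). Part (c) is Lemma~\ref{lem:interior} with $Z=\emptyset$ and $b=C\log n$, together with the bound $\cN(f)\le\gamma\cE(f)$, which follows from (a).

In case (S), part (a) was recalled in Section~\ref{sec:back}. For (b) and (c) we use a sweeping argument in the style of \cite{SZ}, which needs SSM on cubes only.

Put $w_0=\lceil\log^3n\rceil$, $m=4^d$ and $L=8(m+1)w_0$. Cover $[0,\ell-1]$ by the intervals $[jL/2,jL/2+L]$, $j=0,1,\dots$, moving the last one left so that it ends at $\ell-1$. Products of these intervals are cubes. Sorting their indices modulo $4$ gives $m$ families, and cubes in one family are at least $L/2$ apart.

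For a cube $Q$, let $Q^\circ$ be its set of unpinned vertices with no neighbor in $V\setminus Q$. Given the spins off $Q^\circ$, the measure on $Q$ is a Potts measure $\mu'$ with a boundary condition. For every $v$, some cube $Q\ni v$ of the cover has all unpinned vertices of $v^{+mw_0}$ in $Q^\circ$. Given $W$, let $W_i\subseteq W^{+L}$ be the union of the sets $Q^\circ$ over the cubes of family $i$ that meet $W$. Let $\Pi_i=\mu[\,\cdot\mid\sigma_{V\setminus W_i}]$.

Let $u>0$ depend only on the spins in $S$. We claim that changing one unpinned spin $x\notin W_i\cup S^{+w_0}$ changes $\Pi_iu$ by a factor $1+\err$. We may assume that $x$ is adjacent to $Q^\circ$ for a cube $Q$ of the family. This cube is unique, and we average over the other cubes first. The change at $x$ reweights $\mu'$ by a function $g_x$ of the neighbors of $x$, which is bounded above and below. It thus suffices to show that $\mu'[g_x\mid\sigma_{S\cap Q}]$ is constant up to $\err$.

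Take a cube $Q'\subseteq Q$ of side $w_0$ that contains all vertices of $Q$ within distance $w_0/3$ of $x$. It is disjoint from $S$. Condition on $Q\setminus Q'$ and on the vertices of $Q'$ adjacent to it. Changing the latter spins one at a time and applying SSM in $Q'$ proves the claim.

Hence $\Pi_iu$ is within a factor $1+\err$ of a function of the spins in $S^{+w_0}\setminus W_i$. Apply this for $i=1,\dots,m$. A vertex $v$ left in the final set is the end of a chain of unpinned vertices, all within distance $mw_0$ of $v$, whose $i$-th member lies outside $W_i$. By the choice of the cover, this is impossible for $v\in W$. So
\begin{equation}\label{eq:sweep}
\Pi_m\cdots\Pi_1u\ \text{ is within a factor $1+\err$ of a function of the spins in }S^{+L}\setminus W .
\end{equation}

For (b), take $S=S_1$ and $W=S_1^{+L}$. The function in \eqref{eq:sweep} is then constant, and the sets $W_i$ avoid $S_2$. Thus $\mu[u\mid\sigma_{S_2}]=(1+\err)\mu[u]$, and by continuity this extends to indicators $u$.

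For (c), we may assume $h>0$. The conditional form of \eqref{eq:var} gives $\mu[h\log u]\le\Ent_{W_i}h+\mu[h\log\Pi_iu]$ for all $u>0$. Starting from $u=h$,
\[
\Ent h\le\sum_i\Ent_{W_i}h+\mu[h\log(\Pi_m\cdots\Pi_1h)].
\]
By \eqref{eq:sweep} and \eqref{eq:var}, the last term is at most $\Ent(\mu[h\mid\sigma_{V\setminus W}])+\err$. Therefore $\Ent_Wh\le\sum_i\Ent_{W_i}h+\err$. The LSI on cubes and tensorization give $\Ent_{W_i}h\le C\cE_{W_i}(\sqrt h)$.
\end{proof}

\section{Locality of the SW dynamics}\label{sec:local}

From now on we assume (F) or (S). From a monochromatic start, the first steps may create a giant cluster. We show that this stops after a bounded time.

\begin{theorem}\label{thm:shatter}
There is a constant $k_0$ such that, for every initial state, every $t\ge k_0$, every $v$ and every $r<\ell/2$, the probability that $v$ is $r$-long in $A_t$ is at most $Ce^{-cr}$.
\end{theorem}

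\subsection{Proof of Theorem~\ref{thm:shatter}}

Let $Q\subseteq V$. A \emph{controlled step} in $Q$ first percolates on the monochromatic edges of $E(Q)$. Clusters containing a pinned vertex keep their spin. Any other cluster is \emph{exposed} if it has a neighbor in $V\setminus Q$, and \emph{internal} otherwise. A controller chooses the spins of the exposed clusters as a function of the current spins and edges in $Q$. The internal clusters then receive independent uniform spins.

\begin{lemma}\label{lem:control}
Let $k$ be a large constant, put $R=k^{d+2}+k+1$, and suppose $\Lambda^{+R}\subseteq Q$. If a controlled step takes the law $\eta$ to $\eta'$, then
\[
D(\eta'_\Lambda\|\mu_\Lambda)\le\frac{1+\theta}2\,D(\eta_{\Lambda^{+R}}\|\mu_{\Lambda^{+R}})+C|\Lambda^{+R}|e^{-ck},
\]
where $c,C$ do not depend on $k$.
\end{lemma}

\begin{proof}
Write $D_0=D(\eta_{\Lambda^{+R}}\|\mu_{\Lambda^{+R}})$ and $K=k^{d+2}$. Let $\tau$ be the output of the step, and let $A^0$ be its set of open edges inside $\Lambda^{+R}$. We build a configuration $(\tau',A')$ on all of $G$ to which Lemma~\ref{lem:smooth} applies.

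Extend $A^0$ to $\tilde A\subseteq E$ using the conditional law of $\rho$, with fresh randomness. By data processing, the law of $\tilde A$ has relative entropy at most $D_0$ with respect to $\rho$.

Let $\mathcal U$ be the union of the clusters of $A^0$ that meet $\Lambda$, reach distance $R$ from $\Lambda$, and contain no pinned vertex. Let $Y_j$ be the set of vertices of $\mathcal U$ at distance $j$ from $\Lambda$. For $1\le j\le K$ these vertices are $k$-long. By \eqref{eq:long}, there is a deterministic $j\in\{1,\dots,K\}$ with
\begin{equation}\label{eq:thin}
\EE|Y_j|\le K^{-1}\big((5k)^dD_0+2|\Lambda^{+R}|\pi_k\big).
\end{equation}
Let $J$ be the set of open edges from $Y_j$ to vertices at distance $j+1$ from $\Lambda$, and put $A'=\tilde A\setminus J$. Then $|J|\le2d|Y_j|$.

Call a cluster of $A'$ \emph{special} if it meets $\Lambda\cap\mathcal U$. A special cluster lies in $\mathcal U\cap\Lambda^{+j}$ and meets $Y_j$. In particular it is not a single vertex, and there are at most $|Y_j|$ special clusters. Define $\tau'$ by giving each special cluster its spin in $\tau$, and by coloring all other clusters of $A'$ by the usual SW rule, with fresh randomness.

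A vertex of $\Lambda\setminus\mathcal U$ is of one of two kinds. It may be joined to a pinned vertex in $A^0$, and then also in $A'$. Otherwise its cluster in $A^0$ is an internal cluster of the controlled step and is also a cluster of $A'$. Hence $\tau'_\Lambda$ has law $\eta'_\Lambda$.

Let $g$ be the density of the law of $(\tau',A')$ with respect to $\nu$. It does not depend on the spins of isolated unpinned vertices. Data processing and Lemma~\ref{lem:smooth} give
\[
D(\eta'_\Lambda\|\mu_\Lambda)\le\theta\Ent_\nu g.
\]

It remains to bound $\Ent_\nu g$. By convexity, the conditional law of $\tau'$ given $A'$ contributes at most $\EE|Y_j|\log q$. The law of $A'$ contributes $-\mathsf S(A')-\EE\log\rho(A')$, where $\mathsf S$ is Shannon entropy. Closing an edge multiplies $\rho$ by at least $e^{-\beta}$. Also $\mathsf S(A')\ge\mathsf S(\tilde A)-\mathsf S(J)$, and
\[
\mathsf S(J)\le k\,\EE|J|+\log\sum_{I\subseteq E(\Lambda^{+R})}e^{-k|I|}\le k\,\EE|J|+d|\Lambda^{+R}|e^{-k}.
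\]
Altogether,
\[
\Ent_\nu g\le D_0+Ck\,\EE|Y_j|+d|\Lambda^{+R}|e^{-k}\le(1+C/k)D_0+C|\Lambda^{+R}|e^{-ck},
\]
by \eqref{eq:thin} and \eqref{eq:decay}. For large $k$ we have $\theta(1+C/k)\le(1+\theta)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shatter}]
Put $L=k+kR$ and $Q_v=v^{+L}$. Run $k$ controlled steps in $Q_v$ from any state. Apply Lemma~\ref{lem:control} to the sets $v^{+(k+iR)}$ for $i=k-1,\dots,0$. The initial relative entropy is at most $b_0|Q_v|$, which is polynomial in $k$. So the final relative entropy on $v^{+k}$ is at most $Ce^{-ck}$. By Pinsker's inequality and Lemma~\ref{lem:long}, $v$ is $k$-long in the next percolation with probability at most $\delta_k=Ce^{-ck}$, whatever the controller does.

For a configuration $x$ on $Q_v$, let $\varphi_{v,s}(x)$ be the largest probability, over controllers, that $v$ is $k$-long in the percolation following $s$ controlled steps from $x$. Thus $\varphi_{v,k}\le\delta_k$. Suppose the boxes $Q_{v_1},\dots,Q_{v_m}$ are disjoint. In a true SW step, reveal the edges, and then the spins of all clusters not internal to any of these boxes. The percolations in different boxes are independent, and so are the spins of the internal clusters. Each box is thus offered one of the choices available to its controller, and
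\[
P\Big(\prod_i\varphi_{v_i,s}\Big)\le\prod_i\varphi_{v_i,s+1}.
\]
Consequently, for $t\ge k$, all of $v_1,\dots,v_m$ are $k$-long in $A_t$ with probability at most $\delta_k^m$.

If $v$ is $r$-long, there is an open path of $k$-long vertices from $v$ to distance $r-k-1$. Put $v_0=v$, and let $v_{i+1}$ be the vertex following the last visit of this path to $v_i^{+2L}$. This produces at least $m=\lfloor(r-k-1)/(2L+1)\rfloor$ further vertices with disjoint boxes, consecutive ones being at distance $2L+1$. There are at most $(4L+3)^{dm}$ such sequences. Fix $k=k_0$ so large that $(4L+3)^d\delta_k\le1/e$. A union bound gives probability at most $e^{-m}$.
\end{proof}

\subsection{Good initial states}

Fix $r=T=\lceil\log^3n\rceil$. We couple all initial states as in \cite{NS,BCPSV}. At each step every edge has an independent coin, every vertex has an independent uniform spin, and a cluster without pinned vertices takes the spin of its first vertex in a fixed order. We call these variables the \emph{noise}.

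Call $y$ \emph{good} if, starting from $y$, the probability that some vertex is $r$-long in one of $A_0,\dots,A_T$ is at most $e^{-cr/2}$, with $c$ from Theorem~\ref{thm:shatter}. By Markov's inequality, $X_{k_0}$ is good with probability $1-\err$ from any start. In particular, the good states have $\mu$-measure $1-\err$. Writing $\Delta_y(t)$ for the distance to $\mu$ from the start $y$, we also get
\begin{equation}\label{eq:good}
\Delta(t+k_0)\le\max_{y\ \rm good}\Delta_y(t)+\err .
\end{equation}

\begin{lemma}\label{lem:local}
Let $y$ be good and $t\le T$. With probability $1-\err$, the following holds for all $v$. The spin $X_t(v)$ of the chain started from $y$ equals a fixed function of the initial spins and the noise in $v^{+rt}$. It also equals the spin at $v$ of the chain started from any state that agrees with $y$ on $v^{+rt}$.
\end{lemma}

\begin{proof}
If $v$ is not $r$-long, its cluster in $E_r(v)$ either contains a pinned vertex or is its entire cluster. In both cases the new spin of $v$ is read off from the spins and noise in $v^{+r}$. The property of being $r$-long is read off from the same data. Now use induction on $t$.
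\end{proof}

For $m\ge2$ put $s(m)=\lceil C\log m\rceil$. If $C$ is large, the third bound of Lemma~\ref{lem:contract} gives $\|P^{s(m)}h-1\|_2\le1$ for every density $h$ that depends on at most $m$ spins, since $\|h\|_2^2\le e^{b_0m}$. By reversibility, for $|S|\le m$, $t\ge s=s(m)$, and any $y$ and $f$,
\begin{equation}\label{eq:hyper}
\big|\mu[P^tf\mid\sigma_S=y_S]-\mu[f]\big|\le\|P^{t-s}f-\mu[f]\|_2 .
\end{equation}

Given a good $y$, a time $t\le T$ and a set $B$, let $\zeta_B$ be the law of $X_t(B)$ when $X_0$ is drawn from $\mu$ conditioned to agree with $y$ on $B^{+rT}$. By Lemma~\ref{lem:local}, $\zeta_B$ is within $\err$ of the law of $X_t(B)$ started from $y$. Apply \eqref{eq:hyper} with $f$ the normalized indicator of a configuration on $B$. If $|B^{+rT}|\le m$ and $t\ge2s(m)$, this gives
\begin{equation}\label{eq:block}
\|\zeta_B/\mu_B-1\|_\infty\le\lambda^{t-2s(m)} .
\end{equation}

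\section{A lower bound for the SW dynamics}\label{sec:lower}

\begin{lemma}\label{lem:lower}
Let $t\le T$. Let $f_1,f_2,\dots$ be functions bounded by $1$ that depend on sets $B_1,B_2,\dots$ at mutual distance greater than $3rT$. If $\Sigma=\sum_i\Var(P^tf_i)\ge1$, then $\Delta(t)\ge1-C/\Sigma$.
\end{lemma}

\begin{proof}
Center the $f_i$, so that $|f_i|\le2$, and put $\Phi(x,x')=\sum_iP^tf_i(x)\,f_i(x')$. For a stationary pair $(X_0,X_t)$, the mean of $\Phi$ is $\Sigma$. For a pair of independent samples from $\mu$, its mean is $0$. In both cases the second moments of the summands add up to at most $4\Sigma$.

By Lemma~\ref{lem:local}, the $i$-th summand is within $\err$ in $L^1$ of a bounded function of the data in $B_i^{+rT}$. By Proposition~\ref{prop:three}(b), distinct summands therefore have covariance $\err$. Chebyshev's inequality shows that the event $\{\Phi\ge\Sigma/2\}$ separates the two laws of the pair by $1-C/\Sigma$. The total variation distance between these laws is the $\mu$-average of $\Delta_y(t)$, which is at most $\Delta(t)$.
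\end{proof}

\begin{corollary}\label{cor:lower}
There are $c,c_0>0$ such that $\lambda\ge c$ and $\Delta(\lceil c_0\log n\rceil)\to1$.
\end{corollary}

\begin{proof}
We use the test function of \cite{BCPSV} and the spectral convexity argument of \cite{HS}. Let $f=\mathbf 1(\sigma_u=\sigma_v)$ for an edge $uv$ with unpinned endpoints, and let $\bar f=f-\mu[f]$. Then $\nu[f\mid A]$ equals $1$ if $uv$ is open and $1/q$ if $u$ is isolated. Both events have probability bounded below, so
\[
\mu[\bar fP\bar f]=\Var_\nu(\nu[f\mid A])\ge c.
\]
Hence $\lambda\ge c$. By the spectral theorem and Jensen's inequality, $\Var(P^tf)\ge c^{2t+1}$. Apply Lemma~\ref{lem:lower} to $n/\log^Cn$ well separated edges, with $c_0$ small.
\end{proof}

\section{Cutoff for the SW dynamics}\label{sec:cutoff}

Fix a good initial state $y$. Let $h_t=P^th_0$ be the density of $X_t$, and let $D_t=\Ent h_t$. The next lemma reduces this entropy to independent blocks.

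\begin{lemma}\label{lem:reduce}
Let $1\le t\le T$, and let $L$ be an integer with $(\log n)^{10d}\le L\le\ell/4$. There is a family $\mathcal B$ of disjoint boxes of side less than $2L$ such that
\begin{align}
D_t&\le\sum_{B\in\mathcal B}D(\zeta_B\|\mu_B)+L^{-1/4}D_{t-1}+\err,\label{eq:reduce}\\
\Big\|\bigotimes_{B\in\mathcal B}\zeta_B-\bigotimes_{B\in\mathcal B}\mu_B\Big\|_{\textsc{tv}}&\le\Delta_y(t)+\err .\label{eq:tv}
\end{align}
\end{lemma}

\begin{proof}
Put $w=\lfloor\sqrt L\rfloor$, so that $w\ge rT$. For $a\in\Z/\ell\Z$, let $W_a$ be the set of vertices having some coordinate within cyclic distance $w$ of $\{a+jL:0\le j<\lfloor\ell/L\rfloor\}$. Each vertex belongs to $W_a^{+w}$ for at most a fraction $d(4w+1)/L$ of the values of $a$.

Average Proposition~\ref{prop:three}(c) over $a$, and use the bound $\cE(\sqrt{h_t})\le\kappa D_{t-1}$ from Lemma~\ref{lem:contract}. For some $a$ we obtain
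\[
\Ent_{W_a}h_t\le C\Big(\frac wL+\frac{(\log n)^{2d+1}}{w}\Big)D_{t-1}+\err\le L^{-1/4}D_{t-1}+\err .
\]

The set $V\setminus W_a$ is a union of boxes of side less than $2L$ at mutual distance greater than $2w$. Let $\mathcal B$ be this family. By Lemma~\ref{lem:local}, the law of $X_t$ on $V\setminus W_a$ is within $\err$ of $\bigotimes_B\zeta_B$. By Proposition~\ref{prop:three}(b), the marginal of $\mu$ on this set is within a factor $1+\err$ of $\bigotimes_B\mu_B$. This proves \eqref{eq:tv}. It also shows that the relative entropy of these two marginals is $\sum_BD(\zeta_B\|\mu_B)+\err$. That relative entropy equals $D_t-\Ent_{W_a}h_t$, which proves \eqref{eq:reduce}.
\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:upper} and Corollary~\ref{cor:lower}, $\tmix=\Theta(\log n)$. For large $n$, the time $t_1=\tmix(1-\eps)$ lies in $[c_0\log n,C\log n]$.

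Take $L=\lceil n^a\rceil$, where $a\in(0,1/d)$ is a small constant independent of $\eps$. For boxes of side less than $2L$ we can use \eqref{eq:block} with $m=Cn^{ad}$. Choose $a$ so that $2s(m)\le\frac12c_0\log n$. Then for $t_1\le t\le T$, the densities $u_B=\zeta_B/\mu_B$ satisfy $|u_B-1|\le1/2$.

For such $t$ we have $\Delta_y(t)\le1-\eps$. The Hellinger affinity of two laws is at least one minus their total variation distance, so \eqref{eq:tv} gives
\[
\frac\eps2\le\prod_B\mu_B[\sqrt{u_B}]\le\exp\Big(-\frac12\sum_B\mu_B[(\sqrt{u_B}-1)^2]\Big).
\]
Since $u_B\le3/2$,
\[
D(\zeta_B\|\mu_B)\le\mu_B[(u_B-1)^2]\le5\,\mu_B[(\sqrt{u_B}-1)^2].
\]
Therefore \eqref{eq:reduce} becomes
\[
D_t\le10\log(2/\eps)+1+n^{-a/4}D_{t-1}\qquad(t_1\le t\le T).
\]

As $D_{t_1}\le b_0n$, the entropy is at most $C\log(1/\eps)$ after $\lceil4/a\rceil$ further steps. By Lemma~\ref{lem:contract}, another $C\log(1/\eps)$ steps bring it below $\eps^2/2$. Pinsker's inequality then gives $\Delta_y\le\eps/2$. This holds for every good $y$, so \eqref{eq:good} yields $\tmix(\eps)\le t_1+C\log(1/\eps)$.
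\end{proof}

We turn to the torus. Put $L=\lceil(\log n)^{10d}\rceil$, $m_*=L+rT$ and $s=s((2m_*+1)^d)$, so that $s=O(\log\log n)$. By \eqref{eq:block} and \eqref{eq:reduce},
\[
D_t\le n\lambda^{2(t-2s)}+L^{-1/4}D_{t-1}+\err\qquad(2s\le t\le T).
\]
Since $L^{-1/4}\le\lambda^2/2$ and $D_{2s}\le b_0n$, induction gives
\begin{equation}\label{eq:sharp}
D_t\le Cn\lambda^{2(t-2s)}+\err\qquad(2s\le t\le T).
\end{equation}

For a matching lower bound, we need the rate $\lambda$ to be visible in local functions. Define
\[
\alpha(t,m)=\max\big\{\|P^tf-\mu[f]\|_2:\ |f|\le1,\ f\text{ depends only on the spins in }0^{+m}\big\}.
\]
This quantity is at most $\lambda^t$. It is nonincreasing in $t$ and nondecreasing in $m$.

\begin{lemma}\label{lem:visible}
On the torus, for every constant $C_1$ and all large $n$, we have $\alpha(t,m_*)\ge c\lambda^{t+s}$ for $1\le t\le C_1\log n$.
\end{lemma}

We first finish the proof of the theorem.

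\begin{proof}[Proof of Theorem~\ref{thm:location}]
Recall that $c\le\lambda\le\sqrt\theta$, and let $t_*=\log n/(2\log(1/\lambda))$. By \eqref{eq:sharp}, Pinsker's inequality and \eqref{eq:good}, we have $\Delta(t)\to0$ for $t\ge t_*+C\log\log n$.

For the other direction, apply Lemma~\ref{lem:lower} to $n/\log^Cn$ well separated translates of the function attaining $\alpha(t,m_*)$. By Lemma~\ref{lem:visible}, $\Sigma\ge cn\lambda^{2t+2s}/\log^Cn$. This tends to infinity at $t=\lfloor t_*-C'\log\log n\rfloor$ if $C'$ is large. Hence $\tmix(\eps)=t_*+O(\log\log n)$.

It remains to compare tori of sides $\ell\le\ell'\le\ell^2$. Take $t=\lceil\log n\rceil$, and let $m$ be the larger of their two values of $m_*$. By Lemma~\ref{lem:mix}(a), the two Potts measures have marginals within $\err$ on any box of polylogarithmic side. By Lemma~\ref{lem:local}, the two values of $\alpha(t,m)$ then differ by $\err$. Lemma~\ref{lem:visible} gives
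\[
c\,\lambda_{\ell'}^{\,t+O(\log\log n)}\le\lambda_\ell^{\,t}+\err,
\]
and the same holds with $\ell$ and $\ell'$ exchanged. Thus $|\log\lambda_\ell-\log\lambda_{\ell'}|\le C\log\log n/\log n$. Summing along $\ell,\ell^2,\ell^4,\dots$ extends this bound to all $\ell'\ge\ell$. So $\lambda_\ell$ converges at this rate to a limit in $[c,\sqrt\theta]$. Replacing $\lambda$ by $\lambda_\infty$ changes $t_*$ by $O(\log\log n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:visible}}

Put $N=\lceil\log n\rceil$ and $t'=N(t+s)$. Since $t'=O(\log^2n)$, any $\err$ is smaller than $n^{-C}\lambda^{2t'}$ for every fixed $C$. We bound $\alpha(t',L)$ from both sides.

\emph{Lower bound.} Consider a time $j\in[t'+s,t'+s+N]$ and a box $B$ of side less than $2L$. By \eqref{eq:hyper} and translation invariance, $\|\zeta_B/\mu_B-1\|_1\le\alpha(j-s,L)\le\alpha(t',L)$. Together with \eqref{eq:block}, this gives
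\[
D(\zeta_B\|\mu_B)\le\|\zeta_B/\mu_B-1\|_\infty\,\|\zeta_B/\mu_B-1\|_1\le\lambda^{t'-s}\alpha(t',L).
\]
Apply \eqref{eq:reduce} $N$ times, starting from the bound \eqref{eq:sharp} at time $t'+s$. For every good start,
\[
D_{t'+s+N}\le2n\lambda^{t'-s}\alpha(t',L)+CnL^{-N/4}\lambda^{2(t'-s)}+\err .
\]
On the other hand, $\lambda^j\le2\Delta(j)$ for all $j$ \cite[Section 12.2]{LP}. By \eqref{eq:good} and Pinsker's inequality, some good start therefore has
\[
D_{t'+s+N}\ge c\lambda^{2(t'+s+N)}\ge n^{-C}\lambda^{2t'}.
\]
Since $L^{-N/4}$ is smaller than any fixed power of $1/n$, we conclude that
\begin{equation}\label{eq:alow}
\alpha(t',L)\ge n^{-C}\lambda^{t'} .
\end{equation}

\emph{Upper bound.} Let $|f|\le1$ depend on the spins in $0^{+m}$, and suppose that $m'=m+r(t+s)\le m_*$. Put
\[
\tilde f=\mu[P^{t+s}f\mid\sigma_{0^{+m'}}]-\mu[f].
\]
By \eqref{eq:hyper}, $\|\tilde f\|_\infty\le\alpha(t,m)$. By Lemma~\ref{lem:local}, $P^{t+s}f-\mu[f]$ is within $\err$ of $\tilde f$ in $L^2(\mu)$. Hence, for all $j\ge0$,
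\[
\alpha(t+s+j,m)\le\alpha(t,m)\,\alpha(j,m')+\err .
\]
Iterate this $N$ times, starting from $m=L$. The radius never exceeds $L+rt'\le m_*$, so
\[
\alpha(t',L)\le\alpha(t,m_*)^N+\err .
\]
Compare with \eqref{eq:alow} and take $N$-th roots. Since $n^{-C/N}\ge c$, we obtain $\alpha(t,m_*)\ge c\lambda^{t+s}$. \qed

\end{document}
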